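\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ff}{{\mathbb F}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Mfr}{{\mathfrak M}}
\newcommand{\Nfr}{{\mathfrak N}}
\newcommand{\Lfr}{{\mathfrak L}}
\newcommand{\Tfr}{{\mathfrak T}}
\newcommand{\Sfr}{{\mathfrak S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\ad}{{\rm ad}}

\begin{document}

\title{Maximal $\Phi$-modules and unobstructed crystalline lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Our starting point is the article \cite{PR} of Pappas and Rapoport. Following Kisin \cite{K1}, they study the deformations of a local Galois representation through the lattices in its $\Phi$-module. In height one, this is possible because the deformations of a lattice are governed by a local model. In larger height a lattice has to satisfy a monodromy condition, and its deformations are in general obstructed. The purpose of this paper is to show that \emph{every} mod $p$ representation contains a canonical lattice for which all obstructions vanish. As a result, every mod $p$ representation has a canonical Hodge type in which its crystalline deformation ring is a power series ring.

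Let $p$ be any prime and let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$, residue field $k$ and ramification index $e$. Put $W=W(k)$, and let $E(u)\in W[u]$ be the minimal polynomial of a uniformizer $\pi$. Let $\O\subset\bar\Q_p$ be the ring of integers in a finite extension of $\Q_p$, with residue field $\Ff$. We assume that $E$ splits over $W\otimes_{\Z_p}\O$, and fix a factorization
\begin{equation}\label{split}
E(u)=(u-\pi_1)\cdots(u-\pi_e),\qquad \pi_a\in W\otimes_{\Z_p}\O .
\end{equation}
This is no condition on $\O$ if $K$ is unramified. In general it holds once $\O$ contains all conjugates of $\O_K$.

A \emph{Hodge type} is a family of integers $\lambda_{\psi,1}\leq\dots\leq\lambda_{\psi,d}$, indexed by the embeddings $\psi:K\to\bar\Q_p$. We call it \emph{effective} if all $\lambda_{\psi,i}\geq0$, and write $|\lambda|=\sum\lambda_{\psi,i}$. Our convention is that $\Z_p(-1)$ has Hodge--Tate weight $1$. For a continuous representation $\bar\rho:G_K\to GL_d(\Ff)$, let $R^\lambda_{\bar\rho}$ be Kisin's framed crystalline deformation ring \cite{K3}. This is the reduced, $p$-torsion free quotient of the universal lifting ring over $\O$ whose $\bar\Z_p$-points are the crystalline lifts of $\bar\rho$ of Hodge type $\lambda$.

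\begin{thm}\label{main}
To every continuous $\bar\rho:G_K\to GL_d(\Ff)$ there is attached an effective Hodge type $\lambda=\lambda(\bar\rho)$ with the following properties.

\smallskip
\noindent (i) The ring $R^{\lambda}_{\bar\rho}$ is non-zero and formally smooth:
$$
R^\lambda_{\bar\rho}\simeq\O[[x_1,\dots,x_n]],\qquad n=d^2+\#\{(\psi,i,j)\mid \lambda_{\psi,i}<\lambda_{\psi,j}\}.
$$

\noindent (ii) If $\bar\rho$ has a crystalline lift over $\bar\Z_p$ of effective Hodge type $\kappa$, then $|\kappa|\geq|\lambda|$. In case of equality we have, for every $\tau:k\to\bar\Ff_p$ and every $m\leq d$,
$$
\sum\nolimits_{\psi|\tau}\sum\nolimits_{i\leq m}\kappa_{\psi,i}\ \leq\ \sum\nolimits_{\psi|\tau}\sum\nolimits_{i\leq m}\lambda_{\psi,i}.
$$

\noindent (iii) The type $\lambda$ depends only on the restriction of $\bar\rho$ to the inertia group.

\smallskip
\noindent (iv) If $\bar\rho$ is, as a $\Z_p[G_K]$-module, a subquotient of a lattice in a crystalline representation with Hodge--Tate weights in $[0,h]$, then all $\lambda_{\psi,i}\leq\lceil ph/(p-1)\rceil$.
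\end{thm}

The type $\lambda(\bar\rho)$ is defined in (\ref{lambda}). If $K$ is unramified, it is characterized by (i) and (ii). If $K$ is ramified, the same is true of the sums $\sum_{\psi|\tau}\lambda_{\psi,i}$, and these are distributed among the $\psi|\tau$ as evenly as possible. Properties (ii) and (iii) make $\lambda(\bar\rho)$ a higher-dimensional analogue of the minimal weight that Serre \cite{Se} attaches to a two-dimensional representation.

\begin{cor}\label{witt}
If $K$ is unramified over $\Q_p$ and $\Ff$ is any finite field of characteristic $p$, then every continuous $\bar\rho:G_K\to GL_d(\Ff)$ lifts to a crystalline representation $G_K\to GL_d(W(\Ff))$.
\end{cor}

Let us compare this with earlier work. After partial results such as \cite{GHLS}, Emerton and Gee \cite{EG} proved that every $\bar\rho$ has a crystalline lift over $\bar\Z_p$. Their proof rests on the geometry of their moduli stack and does not control the ring of coefficients. Theorem \ref{main} gives an independent proof of the existence of crystalline lifts, over a prescribed ring. With no condition from $p$-adic Hodge theory imposed, lifts to $W(\Ff)/p^2$ were found by B\"ockle \cite{Bo}, and lifts to $W(\Ff)$ recently by Luo \cite{Lu}.

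Formal smoothness of crystalline deformation rings is classical in the Fontaine--Laffaille range \cite{Ram}, \cite{CHT}, comp.\ also \cite{BoL}. Slightly beyond that range there are resolutions in the style of Kisin \cite{Ba}, \cite{BLL}. These results bound the weights in terms of $p$, and thereby restrict $\bar\rho$. In Theorem \ref{main} there is no restriction on $p$, $K$, $d$ or $\bar\rho$. Note also that the bound in (iv) is independent of $d$ and of $K$. On the other hand, the lifts of \cite{EG} have regular weights and are potentially diagonalizable, and we claim neither for ours. For instance, $\lambda(\bar\rho)=0$ if $\bar\rho$ is unramified. We do show that $\lambda(\bar\rho)$ is regular on a dense open part of the Emerton--Gee stack.

The lattice we use is the largest $\Phi$-stable lattice which is a prismatic crystal. Maximal objects of this kind go back to Raynaud \cite{Ray}; see \cite{CL}, \cite{Oz}, \cite{Mi} for versions in larger height. The new point is that maximality forces the obstruction space to vanish. The deformations of a lattice are controlled by a three-term complex, which is a concrete form of the syntomic cohomology of an $F$-gauge \cite{Bh}; related complexes appear in \cite{Ab}, \cite{DZ}. By maximality, the first cohomology groups of this complex and of its Tate dual inject into Galois cohomology. Their images are orthogonal, as one expects from the duality theory of Bhatt and Lurie \cite[Ch.~6]{Bh}. A comparison of Euler characteristics then leaves no room for an $H^2$.

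In section 1 we collect what we need about prismatic crystals. In section 2 we construct the maximal lattice and define $\lambda(\bar\rho)$. Section 3 contains the vanishing theorem, and section 4 the deformation theory. In section 5 we prove Theorem \ref{main} and give two applications.

\section{Crystals and Galois representations}

\subsection{}
Let $\Sfr=W[[u]]$, with its Frobenius $\phi(u)=u^p$ and its maximal ideal $\mathfrak m$. Let $S^\bullet$ be the \v Cech nerve of the prism $(\Sfr,(E))$ in the absolute prismatic site of $\O_K$, so that $S^0=\Sfr$. We write $p_0,p_1:\Sfr\to S^1$ for the two face maps, and regard $S^i$ as an $\Sfr$-algebra through its first factor. We use the following facts, cf.\ \cite[Example 2.6]{BS2}, \cite[Lemma 3.5]{DLMS}.

The rings $S^i$ are $\mathfrak m$-adically complete and faithfully flat over each of their $i+1$ factors $\Sfr$. Hence $N\otimes_\Sfr S^i$ is complete for every finite $\Sfr$-module $N$. We have $S^2=S^1\hat\otimes_\Sfr S^1$. Put $v=p_1(u)$. Then $u-v=Ey$ for an element $y\in S^1$, and $S^1$ is topologically generated over $\Sfr$ by the elements $y_i=\delta^i(y)$, $i\geq0$. In particular $p_0\equiv p_1$ modulo $E$, and the kernel $J$ of the degeneracy map $S^1\to\Sfr$ is the closure of the ideal generated by the $y_i$. Modulo $p$ we have $v\in(u)$, and hence $(u)=(v)$ by symmetry.

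\begin{lemma}\label{phiJ}
We have $\phi(J)\subset E\mathfrak mS^1$.
\end{lemma}

\begin{proof}
The ring $S^1/E$ is flat over $\O_K$. For $n\geq1$ we have $\phi^n(E)\phi^n(y)=u^{p^n}-v^{p^n}$, and the image of $\phi^n(E)$ in $\O_K$ is $p$ times a unit. Therefore $\phi^n(y)\in ES^1$, and
\begin{equation}\label{ghost}
\phi^n(y)/E\equiv{\rm unit}\cdot p^{n-1}\pi^{p^n-1}y\pmod E .
\end{equation}
From $\phi(y_i)=y_i^p+py_{i+1}$ we get $\phi^i(y)=p^iy_i+Q_i(y_0,\dots,y_{i-1})$, where $Q_i$ is an integral polynomial without constant or linear term. Assume that $\phi(y_j)\in ES^1$ for $j<i$. Applying $\phi$, we find $\phi^{i+1}(y)\equiv p^i\phi(y_i)$ modulo $E^2$. Since $S^1/E$ has no $p$-torsion, it follows that $\phi(y_i)\in ES^1$, and then from (\ref{ghost}) that $\phi(y_i)/E\in\mathfrak mS^1$. So this holds for all $i$. The lemma follows because $E\mathfrak mS^1$ is closed.
\end{proof}

\subsection{}
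By a \emph{crystal} we mean an $\Sfr$-module $N$ with an isomorphism $\eps:p_1^*N\to p_0^*N$ satisfying the cocycle condition over $S^2$. It defines a cosimplicial module $N^\bullet=N\otimes_\Sfr S^\bullet$, hence a complex, whose first differential is
$$
\partial x=\eps(p_1^*x)-p_0^*x .
$$
We write $H^i(N)$ for its cohomology and $Z(N)\subset N^1$ for the group of $1$-cocycles. Applying the degeneracy $S^2\to\Sfr$ to the cocycle relation shows that $Z(N)\subset N\otimes_\Sfr J$.

The inverse of $\eps$ is obtained by interchanging the two factors. Hence a submodule $N_1\subset N$ is a subcrystal as soon as $\partial N_1\subset N_1^1$. By flatness, finite sums and finite intersections of subcrystals are subcrystals, and $N\mapsto N^\bullet$ commutes with both. If $pN=0$, then $uN$ is a subcrystal.

\begin{prop}\label{cd}
Let $N$ be a crystal which is finitely generated over $k[[u]]$. Then $H^2(N)=0$. The functor $Z$ is exact on such crystals, and $\#Z(N)=\#N$ if $N$ is finite.
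\end{prop}

\begin{proof}
Suppose first that $uN=0$. The formal schemes ${\rm Spf}(S^\bullet/E)$ form the \v Cech nerve of a flat covering of the Hodge--Tate stack of $\O_K$. So $N$ is a quasi-coherent sheaf on this stack, and $N^\bullet$ computes its cohomology. By \cite[Prop.\ 9.5, Example 9.6]{BL} and \cite[Thm.\ 2.5]{AHLB}, this cohomology is also computed by the two-term complex $\Theta:N\to N$ given by the Sen operator. Thus $H^2(N)=0$ and $\#H^0(N)=\#H^1(N)$, and the latter means $\#Z(N)=\#N$.

By d\'evissage, $H^2(N)=0$ for finite $N$. In general $N^\bullet=\varprojlim(N/u^nN)^\bullet$, and the groups $H^1(N/u^nN)$ are finite, so that again $H^2(N)=0$. This implies the exactness of $Z$, and the last assertion follows by d\'evissage.
\end{proof}

\subsection{}\label{BSrecall}
We use the following two theorems of Bhatt and Scholze.

\smallskip
(A) \cite[Cor.\ 3.7]{BS2} There is an exact tensor equivalence $V\mapsto M(V)$ from finite $\Z_p[G_K]$-modules to finite $\Sfr[1/u]$-modules $M$ killed by a power of $p$, equipped with a structure of crystal and an isomorphism of crystals $\Phi:\phi^*M\to M$.

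\smallskip
(B) \cite[Thm.\ 1.2]{BS2} There is an equivalence $T\mapsto\Mfr(T)$ from $G_K$-stable lattices in crystalline representations to crystals $\Mfr$, finite free over $\Sfr$, with an isomorphism $\Phi:\phi^*\Mfr[1/E]\to\Mfr[1/E]$ compatible with $\eps$. It satisfies $\Mfr(T)[1/u]/p^n=M(T/p^n)$.

\smallskip
The pair $(\Mfr(T),\Phi)$ is the module attached to $T$ by Kisin \cite{K2}. In particular, if $T$ has coefficients, then its Hodge--Tate weights at $\psi$ are the exponents of the elementary divisors of $\Phi$ at the point $u=\psi(\pi)$ of the component $\psi|_W$.

We also write $\Phi$ for the $\phi$-semilinear endomorphisms of $M$ and of $M^\bullet$. They commute with $\partial$. For a $\Z_p$-algebra $A$ we put $\Sfr_A=\Sfr\otimes_{\Z_p}A$ and $S^i_A=S^i\otimes_{\Z_p}A$.

\section{The maximal lattice}

\subsection{}
Let $V$ be a $d$-dimensional representation of $G_K$ over $\Ff$. Then $M=M(V)$ is free of rank $d$ over $\Sfr_\Ff[1/u]$. A \emph{lattice} in $M$ is a finite $\Sfr_\Ff$-submodule $\Lfr$ with $\Lfr[1/u]=M$ \emph{which is a subcrystal}. We put
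$$
\Lfr'=\Phi(\phi^*\Lfr).
$$
Then $\Lfr'$ and all $u^n\Lfr$ are lattices. We call $\Lfr$ \emph{effective} if $\Lfr'\subset\Lfr$, and then set $\deg\Lfr=\dim_\Ff\Lfr/\Lfr'$. For effective lattices $\Lfr_1\subset\Lfr_2$, computing $\dim\Lfr_2/\Lfr_1'$ in two ways gives
\begin{equation}\label{deg}
\deg\Lfr_1=\deg\Lfr_2+(p-1)\dim_\Ff\Lfr_2/\Lfr_1 .
\end{equation}

\begin{prop}\label{max}
a) There is an effective lattice $\Mfr\subset M$ which contains all others.

b) If some effective lattice $\Nfr$ satisfies $u^H\Nfr\subset\Nfr'$, then $u^{H+m}\Mfr\subset\Mfr'$, where $m=\lfloor H/(p-1)\rfloor$.

c) The formation of $\Mfr$ commutes with finite extensions of $\Ff$ and with finite unramified extensions of $K$.
\end{prop}

\begin{proof}
We first construct one lattice. Let $L\subset M$ be any finite $\Sfr_\Ff$-submodule with $L[1/u]=M$, and let $\Lfr$ be the kernel of
$$
M\longrightarrow(M/L)\otimes_\Sfr S^1,\qquad x\longmapsto\eps(p_1^*x).
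$$
This map is linear if $\Sfr$ acts on the target through $p_1$. Applying the degeneracy map shows that $\Lfr\subset L$, and $\Lfr\supset u^nL$ for large $n$ because $v\in(u)$ modulo $p$. By flatness, $\Lfr^1$ is the kernel of the induced map
$$
M^1\longrightarrow(M/L)\otimes_\Sfr S^1\otimes_\Sfr S^1=(M/L)\otimes_\Sfr S^2 .
$$
By the cocycle condition, this map sends $\eps(p_1^*x)$ to the class of its pull-back along the face $(02)$. This class is zero for $x\in\Lfr$. Hence $\Lfr$ is a lattice, and $u^n\Lfr$ is effective for large $n$.

Next we bound the effective lattices, as in \cite{K1}, \cite{PR}. Let $\Nfr$ be as in b), let $\Lfr$ be any effective lattice, and let $n$ be the least integer with $\Lfr\subset u^{-n}\Nfr$. Then $pn$ is the least integer with $\Lfr'\subset u^{-pn}\Nfr'$. Since $\Lfr'\subset\Lfr\subset u^{-n-H}\Nfr'$, we get $n\leq m$. A sum of two effective lattices is effective, so a) follows. Moreover $u^{H+m}\Mfr\subset u^H\Nfr\subset\Nfr'\subset\Mfr'$, which is b).

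The extensions in c) replace $M$ by $M\otimes_\Ff\Ff_1$, resp.\ by $M\otimes_kk_1$. The maximal lattice there is stable under ${\rm Gal}(\Ff_1/\Ff)$, resp.\ ${\rm Gal}(k_1/k)$, and so descends to an effective lattice in $M$. This proves c).
\end{proof}

\subsection{}\label{type}
We call $\Mfr$ the \emph{maximal lattice} of $V$. For $\tau:k\to\bar\Ff_p$, define integers $0\leq\mu_{\tau,1}\leq\dots\leq\mu_{\tau,d}$ by
$$
(\Mfr/\Mfr')\otimes_{k\otimes\Ff,\tau}\bar\Ff_p\simeq\bigoplus\nolimits_i\bar\Ff_p[u]/(u^{\mu_{\tau,i}}).
$$
Extend the sequence $\pi_a$ of (\ref{split}) periodically, and put
$$
P_m=(u-\pi_1)\cdots(u-\pi_m),\qquad m\geq0 .
$$
The integers $\mu_{\tau,i}$ depend only on the local factor of $W\otimes\O$ determined by $\tau$. Let $\Delta\in M_d(\Sfr_\O)$ be the matrix which is equal to ${\rm diag}(P_{\mu_{\tau,1}},\dots,P_{\mu_{\tau,d}})$ on this factor.

Number the embeddings above $\tau$ as $\psi_1,\dots,\psi_e$, so that $\psi_a(\pi)$ is the image of $\pi_a$ under the map $W\otimes\O\to\bar\Z_p$ given by $\tau$. We define the Hodge type $\lambda$ of $V$ by
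\begin{equation}\label{lambda}
\lambda_{\psi_a,i}=\#\{b\mid 1\leq b\leq\mu_{\tau,i},\ b\equiv a\bmod e\}.
\end{equation}
These are the exponents of the elementary divisors of $\Delta$ at $u=\psi_a(\pi)$. We have $\sum_a\lambda_{\psi_a,i}=\mu_{\tau,i}$, so $|\lambda|=\deg\Mfr$. We also have
\begin{equation}\label{flag}
\#\{(\psi,i,j)\mid\lambda_{\psi,i}<\lambda_{\psi,j}\}=\sum\nolimits_\tau\sum\nolimits_{i<j}\min(e,\mu_{\tau,j}-\mu_{\tau,i}).
\end{equation}

\section{The vanishing theorem}

\subsection{}
Let $\Lfr$ be any lattice in $M=M(V)$. We have
\begin{equation}\label{incl}
\Phi(Z(\Lfr))\subset Z(u^{e+1}\Lfr'),\qquad\partial\Lfr'\subset Z(u^e\Lfr').
\end{equation}
The first inclusion follows from Lemma \ref{phiJ}, since $Z(\Lfr)\subset\Lfr\otimes J$. The second follows from the first and from the formula
$$
\partial(a\Phi(x))=p_1(a)\,\Phi(\partial x)+(p_1(a)-p_0(a))\,p_0^*\Phi(x),\qquad a\in\Sfr,\ x\in\Lfr .
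$$
Hence we obtain a complex of $\Ff$-vector spaces in degrees $0,1,2$,
$$
C(\Lfr):\quad \Lfr\cap\Lfr'\longrightarrow Z(\Lfr\cap u^e\Lfr')\oplus\Lfr'\longrightarrow Z(u^e\Lfr'),
$$
with differentials $x\mapsto(\partial x,(\Phi-1)x)$ and $(c,b)\mapsto(\Phi-1)c-\partial b$. It is a subcomplex of
$$
C(M):\quad M\longrightarrow Z(M)\oplus M\longrightarrow Z(M).
$$
By (A), we have $H^i(C(M))=H^i(G_K,V)$ for $i=0,1$. Indeed, an extension of the unit object by $M$, together with a lift $s$ of $1$, is the same as a $1$-cocycle $(\partial s,(\Phi-1)s)$ of $C(M)$.

Put $h^i(\Lfr)=\dim_\Ff H^i(C(\Lfr))$. Let $r$ run through the exponents of the elementary divisors of $\Lfr'$ relative to $\Lfr$, for all $\tau$. There are $[k:\Ff_p]\dim V$ of these.

\begin{lemma}\label{euler}
The $h^i(\Lfr)$ are finite, and
$$
h^1(\Lfr)-h^0(\Lfr)-h^2(\Lfr)=\sum\nolimits_r\min(e,\max(0,-r)).
$$
\end{lemma}

\begin{proof}
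Let $\Nfr=u^n\Lfr$, with $n$ so large that $\Nfr\subset\Lfr\cap u^e\Lfr'$ and $\Nfr'\subset u\Nfr$. Then $\Phi$ is topologically nilpotent on $\Nfr$ and on $\Nfr^1$, so that $\Phi-1$ is bijective on $\Nfr$ and on $Z(\Nfr)$. Thus the subcomplex $\Nfr\to Z(\Nfr)\oplus\Nfr\to Z(\Nfr)$ of $C(\Lfr)$ is acyclic. By Proposition \ref{cd} the quotient complex is finite, and the negative of its Euler characteristic is
$$
\dim\Lfr'/(\Lfr\cap\Lfr')-\dim u^e\Lfr'/(\Lfr\cap u^e\Lfr').
$$
This is equal to $\sum_r(\max(0,-r)-\max(0,-r-e))$.
\end{proof}

\subsection{}
Let $\Tfr=\Mfr(\Z_p(1))\otimes_{\Z_p}\Ff$. This is a lattice in $M(\Ff(1))$ with $\Tfr'=u^{-e}\Tfr$. For a lattice $\Lfr$ in $M(V)$, put
$$
\Lfr^\dagger=\Hom_{\Sfr_\Ff}(\Lfr,\Tfr).
$$
This is a lattice in $M(V^*(1))$, with exponents $-r-e$. For every integer $r$,
\begin{equation}\label{sum}
\min(e,\max(0,-r))+\min(e,\max(0,r+e))=e .
\end{equation}

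\begin{lemma}\label{orth}
The images of $H^1(C(\Lfr))$ in $H^1(G_K,V)$ and of $H^1(C(\Lfr^\dagger))$ in $H^1(G_K,V^*(1))$ are orthogonal under the cup product.
\end{lemma}

\begin{proof}
We first note that $H^2(C(\Tfr))=0$. Indeed, $u^e\Tfr'=\Tfr$, and by (\ref{incl}) the map $\Phi$ sends $Z(u^n\Tfr)$ into $Z(u^{pn+1}\Tfr)$. So $\Phi-1$ is bijective on $Z(\Tfr)$.

A $1$-cocycle $(c,b)$ of $C(\Lfr^\dagger)$ defines an extension $0\to\Ff(1)\to V_1\to V\to0$, together with a linear section $s:M(V)\to M(V_1)$ such that $\partial s=c$ and $(\Phi-1)s=b$. Since $c\in\Hom(\Lfr,\Tfr)^1$, the module $\Lfr_1=\Tfr\oplus s(\Lfr)$ is a lattice. Since $b\in\Hom(\Lfr',\Tfr')$, we have $\Lfr_1'=\Tfr'\oplus s(\Lfr')$. By the exactness of $Z$, the sequence
$$
0\longrightarrow C(\Tfr)\longrightarrow C(\Lfr_1)\longrightarrow C(\Lfr)\longrightarrow0
$$
is therefore exact. Hence every class in $H^1(C(\Lfr))$ lifts to $H^1(C(\Lfr_1))$, and its image in $H^1(G_K,V)$ lifts to $H^1(G_K,V_1)$. This image is thus killed by the connecting map to $H^2(G_K,\Ff(1))$. Up to sign, the connecting map is the cup product with the class of $(c,b)$.
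\end{proof}

\subsection{}
Now let $\Mfr$ be the maximal lattice of $V$. Maximality enters through the following lemma.

\begin{lemma}\label{inj}
Let $V_1$ be another representation over $\Ff$, let $\Nfr$ be an effective lattice in $M(V_1)$, and put $\Lfr=\Hom(\Nfr,\Mfr)$. Then the map
$$
H^i(C(\Lfr))\longrightarrow H^i(G_K,\Hom(V_1,V))
$$
is bijective for $i=0$ and injective for $i=1$.
\end{lemma}

\begin{proof}
Let $x:M(V_1)\to M(V)$ be a linear map with $\partial x\in\Lfr^1$ and $b=(\Phi-1)x\in\Lfr'$. It suffices to show that $x\in\Lfr\cap\Lfr'$. Consider
$$
\tilde\Mfr=\Mfr+x(\Nfr).
$$
For $n\in\Nfr$ we have
$$
\eps(p_1^*(x(n)))=(p_0^*x+\partial x)(\eps(p_1^*n))\in x(\Nfr)^1+\Mfr^1,
$$
so $\tilde\Mfr$ is a lattice. Since $\Lfr'=\Hom(\Nfr',\Mfr')$, we also have
$$
\Phi(x(n))=x(\Phi(n))+b(\Phi(n))\in x(\Nfr')+\Mfr'\subset\tilde\Mfr .
$$
So $\tilde\Mfr$ is effective, and $\tilde\Mfr=\Mfr$ by maximality. This means that $x\in\Lfr$, and then $x=\Phi(x)-b\in\Lfr'$.
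\end{proof}

\begin{thm}\label{van}
Let $\Lfr=\End(\Mfr)$. Then $H^2(C(\Lfr))=0$. The space $H^1(C(\Lfr))$ injects into $H^1(G_K,\ad\,V)$, and its dimension exceeds $\dim H^0(G_K,\ad\,V)$ by the number {\rm(\ref{flag})}.
\end{thm}

\begin{proof}
The trace pairing identifies $\Lfr^\dagger$ with $\Hom(\Mfr\otimes\Tfr^{-1},\Mfr)$. Both $\Mfr$ and $\Mfr\otimes\Tfr^{-1}$ are effective, so Lemma \ref{inj} applies to $\Lfr$ and to $\Lfr^\dagger$. Write $g^i=\dim H^i(G_K,\ad\,V)$. Using Tate duality and Lemma \ref{orth}, we obtain
$$
h^0(\Lfr)=g^0,\qquad h^0(\Lfr^\dagger)=g^2,\qquad h^1(\Lfr)+h^1(\Lfr^\dagger)\leq g^1 .
$$
On the other hand, Lemma \ref{euler} and (\ref{sum}) give
$$
h^1(\Lfr)+h^1(\Lfr^\dagger)=g^0+g^2+d^2[K:\Q_p]+h^2(\Lfr)+h^2(\Lfr^\dagger).
$$
By Tate's Euler characteristic formula, the first three terms on the right add up to $g^1$. Hence $h^2(\Lfr)=0$. The last assertion follows from Lemma \ref{euler}, since the exponents of $\Lfr$ are the $\mu_{\tau,i}-\mu_{\tau,j}$.
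\end{proof}

\section{Deformations of the maximal lattice}

\subsection{}
Let $V$ be the space of $\bar\rho$, with $M$, $\Mfr$ and $\Delta$ as in section 2, and put $\Lfr=\End(\Mfr)$. The letters $A$, $B$ denote local Artin $\O$-algebras with residue field $\Ff$. The polynomials $P_m$ are non-zero divisors in $S^i_A$ and units in $\Sfr_A[1/u]$.

Let $\rho:G_K\to GL_d(A)$ lift $\bar\rho$. A \emph{model} of $\rho$ is a subcrystal $\Mfr_A\subset M(\rho)$ which is the $\Sfr_A$-span of an $\Sfr_A[1/u]$-basis $\beta$ of $M(\rho)$ such that
$$
\Phi(\beta)=\beta\cdot\Delta U,\qquad U\in GL_d(\Sfr_A).
$$
We call such a basis \emph{adapted}. For an adapted basis to exist, it is enough that the matrix of $\Phi$ in some basis of $\Mfr_A$ lie in $GL_d(\Sfr_A)\,\Delta\,GL_d(\Sfr_A)$. Thus $\Mfr$ is a model of $\bar\rho$, and by (\ref{deg}) it is the only one. Models are preserved by base change in $A$. Let $\D(A)$ be the set of lifts which have a model.

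\begin{lemma}\label{unique}
a) A lift has at most one model.

b) Let $B\to A$ be surjective and let $\Mfr_B$ be a model over $B$. Then every adapted basis of $\Mfr_B\otimes_BA$ lifts to an adapted basis of $\Mfr_B$.

c) The functor $\D$ is pro-represented by a quotient $R_\D$ of the universal lifting ring of $\bar\rho$.
\end{lemma}

\begin{proof}
a) A composition series of $A$ gives a filtration of $M(\rho)$ with graded pieces $M$. A model induces the lattice $\Mfr$ on each piece. The sum of two models is a finitely generated $\Phi$-stable subcrystal. So it induces on each piece an effective lattice containing $\Mfr$, which has to be $\Mfr$. Hence the sum is equal to each of the two models.

b) The adapted bases of a model over $A$ form a principal homogeneous space under the group of those $g\in GL_d(\Sfr_A)$ for which $\Delta^{-1}g\Delta$ is integral. This condition says that certain entries of $g$ are divisible by given monic polynomials. So the group over $B$ maps onto the group over $A$.

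c) Let $B\to A$ be surjective, let $B_1\to A$ be arbitrary, and consider a lift over $B\times_AB_1$ whose two projections have models. By a), these induce the same model over $A$. By b), they have adapted bases with the same image over $A$. These bases glue, and span a model over $B\times_AB_1$. Hence $\D$ is pro-representable by Schlessinger's criterion \cite{Sch}. It is a subfunctor of the functor of all lifts, so $R_\D$ is a quotient of the universal lifting ring.
\end{proof}

\subsection{}
We now describe models by matrices. We write $X_0$, $X_1$ for the images of a matrix $X$ under $p_0$, $p_1$. Given an adapted basis $\beta$, define $G$ by $\eps(p_1^*\beta)=p_0^*\beta\cdot G$. The matrix of $\eps$ in the basis $\beta'=\beta\Delta$ is
$$
G'=\Delta_0^{-1}G\Delta_1 .
$$
The pair $(U,G)$ satisfies
\begin{align}
&G\in GL_d(S^1_A),\qquad G'\in1+E\cdot M_d(S^1_A),\label{c1}\\
&G'_{01}G'_{12}=G'_{02},\label{c2}\\
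&G'=U_0\,\phi(G)\,U_1^{-1}.\label{c3}
\end{align}
Here (\ref{c2}) is the cocycle condition, and (\ref{c3}) expresses the compatibility of $\Phi$ and $\eps$. The congruence in (\ref{c1}) follows from (\ref{c3}) and Lemma \ref{phiJ}, because $G\equiv1$ modulo $J$. Conversely, by (A), a pair $(U,G)$ with these properties defines a representation of $G_K$ on a free $A$-module of rank $d$, together with a model.

We use the basis $\beta'$ over $\Ff$ to identify $\End(M)^i$ with $M_d(S^i_\Ff[1/u])$. Then $\Lfr'$ consists of the integral matrices, and $\Lfr$ of the matrices $x$ for which $\Delta x\Delta^{-1}$ is integral. The Frobenius is $\Phi(x)=U\phi(\Delta x\Delta^{-1})U^{-1}$.

\begin{thm}\label{smooth}
The ring $R_\D$ is a power series ring over $\O$. The number of variables is $d^2$ plus the number {\rm(\ref{flag})}.
\end{thm}

\begin{proof}
Let $B\to A$ be a surjection whose kernel $(t)$ is isomorphic to $\Ff$. We lift a given pair $(U,G)$ from $A$ to $B$ in three steps. We begin by lifting $U$ arbitrarily.

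\smallskip
1) In $S^1_\O$, the element $v-\pi_a=(u-\pi_a)-Ey$ is a multiple of $u-\pi_a$. By symmetry, the two differ by a unit. Hence $\Delta_0^{-1}\Delta_1\in GL_d(S^1_\O)$, and (\ref{c1}) is equivalent to the following two conditions on $G'$: all entries of $G'-1$ are divisible by $E$; and, on the factor $\tau$, the entry in position $(i,j)$ with $i<j$ is divisible by $Q=P_{\mu_{\tau,j}}/P_{\mu_{\tau,i}}$.

Now $Q$ is a product of consecutive terms of the periodic sequence $u-\pi_a$. So either $Q$ divides $E$, or $E$ divides $Q$. Thus (\ref{c1}) asks that each entry of $G'-1$ be a multiple of a single given polynomial. We can therefore lift $G$ to $B$ so that (\ref{c1}) holds. The other such lifts are given by $(1+tc)G'$, with $c\in(\Lfr\cap u^e\Lfr')^1$.

\smallskip
2) For such a lift, write $G'_{01}G'_{12}=(1+tx)G'_{02}$. Then $x$ is a $2$-cocycle in $\End(M)^\bullet$. Since $G'\equiv1$ modulo $E$, we have $x\in(u^e\Lfr')^2$. Since $1+t\Delta x\Delta^{-1}=G_{01}G_{12}G_{02}^{-1}$ is integral, we have $x\in\Lfr^2$. Replacing $G'$ by $(1+tc)G'$ adds the coboundary of $c$ to $x$. As $H^2(\Lfr\cap u^e\Lfr')=0$ by Proposition \ref{cd}, we can arrange that (\ref{c2}) holds. We are still free to modify $G'$ by any $c\in Z(\Lfr\cap u^e\Lfr')$.

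\smallskip
3) The matrix $G''=U_0\phi(G)U_1^{-1}$ now satisfies the cocycle condition as well. By Lemma \ref{phiJ}, it is congruent to $1$ modulo $E$. It agrees with $G'$ modulo $t$. Therefore
$$
G''=(1+tw)G',\qquad w\in Z(u^e\Lfr').
$$
Replace $G'$ by $(1+tc)G'$ and $U$ by $(1+tb)U$, where $c\in Z(\Lfr\cap u^e\Lfr')$ and $b\in\Lfr'$. Then $G''$ is multiplied on the left by $1+t(\Phi(c)-\partial b)$, so $w$ is replaced by
$$
w+(\Phi-1)c-\partial b .
$$
Since $H^2(C(\Lfr))=0$ by Theorem \ref{van}, we can achieve $w=0$, which is (\ref{c3}).

\smallskip
This proves that $\D$ is formally smooth. For $B=\Ff[t]/(t^2)$, the same computation identifies the lifts of $(U,G)$ with the $1$-cocycles $(c,b)$ of $C(\Lfr)$. The corresponding deformation of $V$ is the class of $(c,b)$ in $H^1(G_K,\ad\,V)$. So the tangent space of $\D$ is the inverse image of $H^1(C(\Lfr))$ in $Z^1(G_K,\ad\,V)$. Its dimension is $d^2-\dim H^0(G_K,\ad\,V)+h^1(\Lfr)$, and we conclude by Theorem \ref{van}.
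\end{proof}

\section{Crystalline deformation rings}

\subsection{}
We now prove Theorem \ref{main}, with $\lambda$ given by (\ref{lambda}).

Consider a $\bar\Z_p$-point of $R_\D$. Its image $A$ is a finite flat local $\O$-algebra. By Lemma \ref{unique}, the models over the rings $A/p^n$ have compatible adapted bases. In the limit we obtain a crystal, free over $\Sfr_A$, with a compatible Frobenius of matrix $\Delta U$. By \S\ref{BSrecall}, the corresponding lift of $\bar\rho$ is crystalline of Hodge type $\lambda$.

Conversely, let $\rho$ be a crystalline lift of effective Hodge type $\kappa$. Choose a ring of coefficients $\O_1\supset\O$ for $\rho$ which contains all conjugates of $\O_K$, with residue field $\Ff_1$. Let $\D_1$ be the functor attached to $\O_1$ and $\bar\rho\otimes\Ff_1$. By Proposition \ref{max} c), it is defined by the same matrix $\Delta$. Base change of models gives a surjection $R_{\D_1}\to R_\D\otimes_\O\O_1$ between quotients of the universal lifting ring. By Theorem \ref{smooth}, it is an isomorphism. We may therefore assume that $\O_1=\O$, so that $\Sfr_\O=\prod_\tau\O[[u]]$.

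The module $\Mfr(\rho)$ is free over $\Sfr$, hence projective over the regular ring $\Sfr_\O$. It is free, since it has rank $d$ on each factor. Let $X_\tau$ be the $\tau$-component of the matrix of $\Phi$. Its $m\times m$ minors are divisible in $\O[[u]]$ by
\begin{equation}\label{minors}
\prod\nolimits_{\psi|\tau}(u-\psi(\pi))^{\kappa_{\psi,1}+\dots+\kappa_{\psi,m}},
\end{equation}
and for $m=d$ the quotient is a unit. Hence $\Mfr(\rho)\otimes_\O\Ff$ is an effective lattice of degree $|\kappa|$. By (\ref{deg}), we get $|\kappa|\geq\deg\Mfr=|\lambda|$. In case of equality this lattice is $\Mfr$, and the reduction of (\ref{minors}) divides $u^{\mu_{\tau,1}+\dots+\mu_{\tau,m}}$. This proves (ii).

Now suppose that $\kappa=\lambda$. By (\ref{minors}), all entries of $X_\tau$ are divisible by $P_{\mu_{\tau,1}}$. Since $\Mfr(\rho)$ reduces to $\Mfr$, some entry of the reduction of $X_\tau$ has valuation exactly $\mu_{\tau,1}$. This entry of $X_\tau$ is a unit multiple of $P_{\mu_{\tau,1}}$. So row and column operations bring $X_\tau$ into the form ${\rm diag}(P_{\mu_{\tau,1}},Y)$. The matrix $Y$ has the remaining elementary divisors, both at the points $\psi(\pi)$ and over $\Ff[[u]]$. By induction, the matrix of $\Phi$ lies in $GL_d(\Sfr_\O)\,\Delta\,GL_d(\Sfr_\O)$. Thus $\Mfr(\rho)/p^n$ is a model for every $n$, and $\rho$ is a point of $R_\D$.

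We have shown that $R_\D$ and $R^\lambda_{\bar\rho}$ have the same $\bar\Z_p$-points. Both are reduced and $p$-torsion free quotients of the universal lifting ring, so they are equal. Now (i) follows from Theorem \ref{smooth}.

Two representations which are isomorphic on inertia become isomorphic over a finite unramified extension of $K$. Hence (iii) follows from Proposition \ref{max} c).

In the situation of (iv), $V$ is a quotient of a lattice $T$ in a crystalline representation with weights in $[0,h]$. The $\Ff$-span of the image of $\Mfr(T)$ in $M(V)$ is an effective lattice $\Nfr$ with $u^{eh}\Nfr\subset\Nfr'$. By Proposition \ref{max} b), we have $\mu_{\tau,i}\leq eph/(p-1)$. Since $\lambda_{\psi,i}\leq\lceil\mu_{\tau,i}/e\rceil$, this gives (iv). \qed

\smallskip
Corollary \ref{witt} is the case $\O=W(\Ff)$.

\begin{Remark}{\rm
a) Let $K$ be unramified and let $\bar\rho$ be Fontaine--Laffaille, with weights in $[0,p-2]$. By Proposition \ref{max} b), the weights $\lambda(\bar\rho)$ lie in the same interval, so they are the Fontaine--Laffaille weights of $\bar\rho$. In this case Theorem \ref{main} (i) is the smoothness theorem of \cite{CHT}.

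b) Some condition on $\O$ is needed when $K$ is ramified. A crystalline character with values in $\Z_p^\times$ is an unramified twist of a power of the cyclotomic character. So for $K=\Q_p(\zeta_p)$ with $p$ odd, a ramified character $G_K\to\Ff_p^\times$ has no crystalline lift over $\Z_p$.}
\end{Remark}

\subsection{}
The mod $p$ cohomology of a variety with good reduction need not be the reduction of a lattice in its $p$-adic cohomology, because of torsion. Nevertheless it has a crystalline lift, with weights close to the expected range.

\begin{cor}
Let $X$ be a smooth proper scheme over $\O_K$. Then the representation $V=H^i_{\text{\rm\'et}}(X_{\bar K},\Ff)$ has a crystalline lift over $\O$ with Hodge--Tate weights in $[0,\lceil pi/(p-1)\rceil]$.
\end{cor}

\begin{proof}
The $i$-th cohomology group $N$ of the reduction modulo $p$ of the prismatic complex of $X$ over $\Sfr$ is a finitely generated crystal, with $N[1/u]\otimes_{\Ff_p}\Ff=M(V)$, by \cite[Thm.\ 1.8]{BS1}. The cokernel of its Frobenius $\phi^*N\to N$ is killed by $E^i$, cf.\ \cite[\S7]{LL}. So the image of $N\otimes\Ff$ in $M(V)$ is an effective lattice $\Nfr$ with $u^{ei}\Nfr\subset\Nfr'$. We conclude as in the proof of (iv).
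\end{proof}

Finally, let $\mathcal X_{d,{\rm red}}$ be the reduced Emerton--Gee stack of $K$. By Proposition \ref{max} c), $\lambda$ is a well-defined function on its $\bar\Ff_p$-points. The following is the only place where we use results of \cite{EG}.

\begin{cor}
The Hodge type $\lambda(\bar\rho)$ is regular for all $\bar\rho$ in a dense open substack of $\mathcal X_{d,{\rm red}}$.
\end{cor}

\begin{proof}
By \cite[Thm.\ 6.4.4]{EG}, every $\bar\rho$ has a crystalline lift with weights in $[0,dp-1]$. So by Theorem \ref{main} (ii), the function $\lambda$ takes only finitely many values. Each $\bar\rho$ lies on the special fiber of the crystalline stack of type $\lambda(\bar\rho)$, which is closed and has dimension (\ref{flag}), by \cite[\S4.8]{EG}. For an irregular type this dimension is less than $[K:\Q_p]\,d(d-1)/2$, which is the dimension of every irreducible component of $\mathcal X_{d,{\rm red}}$, by \cite[Thm.\ 6.5.1]{EG}.
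\end{proof}

\end{document}
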